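\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\av#1{\langle #1\rangle}

\title[Grow-up in the intermediate range]{Grow-up and its maximal rate
for a semilinear parabolic equation in the intermediate range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the equation $u_t-\Delta u=u^p$, $x\in\R^n$, $t>0$,
has positive radially decreasing solutions with
$\|u(\cdot,t)\|_\infty\to\infty$ for every $p$ strictly between the
Sobolev and the Joseph--Lundgren exponents. We find an explicit number
$\beta_*\in(0,1)$ such that radial solutions can grow up as fast as
$\exp(t^\beta)$ if $\beta<\beta_*$, but not if $\beta>\beta_*$.
In the same range we obtain nonstationary solutions converging to
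positive steady states, and radial type~II blow-up in a ball with smooth
time-dependent boundary values.
\end{abstract}

\maketitle

\section{Introduction} \label{sec-intro}

This paper concerns the large-time behavior of positive classical solutions of
\begin{equation} \label{Fuj}
u_t-\Delta u=u^p,\qquad x\in\R^n,\ t>0,
\end{equation}
with bounded continuous initial data $u_0$. Throughout, $n\geq3$ and $p$ lies
in the intermediate range
\begin{equation} \label{range}
p_S:=\frac{n+2}{n-2}<p<p_{JL}:=
\begin{cases} +\infty & \hbox{if }n\leq10,\\
1+\frac4{n-4-2\sqrt{n-1}} & \hbox{if }n>10.\end{cases}
\end{equation}
A global solution is said to \emph{grow up} if
$\|u(\cdot,t)\|_\infty\to\infty$ as $t\to\infty$.

Set $r=|x|$ and $\alpha:=2/(p-1)$. The positive radial steady states are
$U_a(r)=aU_1(a^{1/\alpha}r)$, where $U_a(0)=a>0$, and the singular one
$$U_*(r)=Lr^{-\alpha},\qquad L^{p-1}=\alpha(n-2-\alpha).$$
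If $u$ is a radial solution, then $w:=r^\alpha(u-U_*)$, regarded as a function
of $s=\log r$ and $t$, solves
\begin{equation} \label{eqw}
e^{2s}w_t=w_{ss}+2\sigma w_s+2(n-2-\alpha)w+{\mathcal N}(w),
\end{equation}
where $\sigma:=\frac{n-2}2-\alpha>0$ and
${\mathcal N}(w):=(L+w)^p-L^p-pL^{p-1}w$.
The steady states $U_a$ correspond to a trajectory which tends to the origin
of the phase plane $(w,w_s)$ as $s\to\infty$, see \cite[Section~9]{SPP}.
In the range \eqref{range} the origin is a focus with eigenvalues $-\mu$ and
$-\bar\mu$, where
$$\mu=\sigma+i\omega,\qquad \omega>0,\qquad |\mu|^2=2(n-2-\alpha).$$
Equivalently, the potential
$$V(r):=pU_*^{p-1}(r)=\Bigl(\frac{(n-2)^2}4+\omega^2\Bigr)r^{-2}$$
violates Hardy's inequality, so that all these steady states have infinite
Morse index.

Grow-up is known on both sides of the range \eqref{range}.
If $p\geq p_{JL}$ then the steady states are ordered and suitable solutions
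below $U_*$ grow up, see \cite{PY03}. Algebraic rates were found
in \cite{FWY,Mi06}. If $p=p_S$ and $n=3,4$, then grow-up was predicted
in \cite{FK} and examples were constructed in \cite{dPMW,WZZ}.

In the intermediate range, a solution lying above $U_a$ blows up and a solution
lying below $U_a$ decays to zero, unless it equals $U_a$, see \cite{GNW}.
Global solutions with $u_0+r|\nabla u_0|=o(r^{-\alpha})$ as $r\to\infty$ also
decay, see \cite{Sou} and the earlier radial results in \cite{MM11}.
Pol\'a\v cik and Yanagida \cite{PY14} found unbounded global radial
solutions, but these satisfy $\liminf_{t\to\infty}\|u(\cdot,t)\|_\infty=0$.
Quittner \cite{Qthr} studied the possible behavior of radially nonincreasing
threshold solutions, using his uniqueness theorem for singular self-similar
solutions \cite{Quniq}. In the range \eqref{range} he left open whether such
a solution can grow up, and whether it can converge to a positive
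steady state without being stationary, see \cite[Table~1]{Qthr}.
We are not aware of a later answer to either question.

We answer both questions in the affirmative and determine how fast grow-up can
be. Set
\begin{equation} \label{beta}
\beta_*:=1-\frac2\pi\arg\mu
=\frac2\pi\arcsin\frac{n-2-2\alpha}{\sqrt{8(n-2-\alpha)}}\in(0,1).
\end{equation}
Notice that $\beta_*\to0$ as $p\to p_S$, and $\beta_*\to1$ as $p\to p_{JL}$ if
$n>10$. Our main result is the following.

\begin{theorem} \label{thm-main}
Assume \eqref{range}.

{\rm(i)} If $0<\beta<\beta_*$, then \eqref{Fuj} has a global positive radially
decreasing solution such that, for some $t_0>0$,
$$\|u(\cdot,t)\|_\infty=\exp\bigl((t+t_0)^\beta\bigr)\qquad\hbox{for all }t\geq0.$$

{\rm(ii)} If $\beta>\beta_*$, then every global positive radial solution of
\eqref{Fuj} satisfies
$$\liminf_{t\to\infty}\ \exp(-t^\beta)\,\|u(\cdot,t)\|_\infty=0.$$
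\end{theorem}

Part (ii) needs no assumption on the decay or the monotonicity of $u_0$.
We do not decide the case $\beta=\beta_*$.
Part (i) is a special case of the next theorem, which allows us to prescribe the
norm of the solution exactly.

\begin{theorem} \label{thm-pre}
Assume \eqref{range}. Let $g$ be holomorphic in
$\{t\in\C:|t|>R_0,\ |\arg t|<\theta_0\}$, where $\theta_0\in(\pi/2,\pi)$, and real
for real $t$. Assume that $g'(t)\to0$ as $|t|\to\infty$ and that
$$|\arg(g(t)+C_0)|\leq\theta<\frac\pi2\beta_*$$
for some real constants $C_0,\theta$. Then there exist $t_0>0$ and a global
positive radially decreasing solution of \eqref{Fuj} such that
$$\|u(\cdot,t)\|_\infty=a(t):=e^{g(t+t_0)}\qquad\hbox{for all }t\geq0.$$
Moreover, $u_0/U_*\to1$ as $r\to\infty$, and
$\|u(\cdot,t)-U_{a(t)}\|_\infty=o(a(t))$ as $t\to\infty$.
Every solution with initial data $\tilde u_0\geq u_0$, $\tilde u_0\not\equiv u_0$,
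blows up in finite time.
\end{theorem}

The last assertion says that $u$ is a strong threshold solution in the sense
of \cite{Qthr}. Besides $g(t)=t^\beta$, the following choices are admissible:
\begin{itemize}
\item $g(t)=k\log t$, $k>0$, which gives grow-up at every algebraic rate;
\item $g(t)=\sum_j t/(t+t_j)$, $t_{j+1}\geq2t_j>0$, which gives arbitrarily slow
grow-up;
\item $g(t)=\log a+1/t$, which gives a nonstationary solution converging
uniformly to $U_a$;
\item $g(t)=c_1+c_2\sin\log t$, which gives any arc
$\{U_a:a_1\leq a\leq a_2\}$, $0<a_1<a_2$, as an $\omega$-limit set.
\end{itemize}

Matano and Merle \cite{MM04} proved that in the range \eqref{range} the blow-up
of radial solutions in a ball with zero boundary values is of type~I, that is,
$\|u(\cdot,t)\|_\infty\leq C(T-t)^{-1/(p-1)}$.
Our construction shows that this is not a local property of the equation.

\begin{theorem} \label{thm-II}
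Assume \eqref{range}. There exist $T>0$ and a positive radially decreasing
solution of $u_t-\Delta u=u^p$ in $\{|x|\leq1\}\times[0,T)$ whose boundary values
belong to $C^\infty([0,T])$ and which satisfies
$\|u(\cdot,t)\|_\infty=\exp((T-t)^{-2})$.
\end{theorem}

To prove Theorems~\ref{thm-pre} and~\ref{thm-II} we prescribe
$u(0,t)=e^{\alpha\ell(t)}$ and solve the equation in the direction of $r$, so that
the unstable modes never enter. The evolution in $r$ is well posed for functions
which are bounded and holomorphic in a right half-plane of the variable $t$.
The values of $w$ at $r=1$ behave like $e^{-\mu\ell(t)}$ and
$e^{-\bar\mu\ell(t)}$, and for $\ell(t)=t^\beta$ these functions are bounded in the
half-plane exactly when $\beta\leq\beta_*$.

The proof of Theorem~\ref{thm-main}(ii) uses no analyticity in time. It rests on a
weighted energy identity of Carleman type which extends the monotonicity formula
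of Giga and Kohn \cite{GK}. Near the origin our weight is the reciprocal of a
Wronskian, in the spirit of Zelenyak's Lyapunov functionals \cite{Z}. Far from
the origin it comes from a complex Hamilton--Jacobi equation. To show that a large
solution is close to $U_*$ we use the uniqueness of singular self-similar
solutions, following an idea from \cite{MM04}, and then a three-cylinder argument
familiar from unique continuation, cf.~\cite{EFV}.

By $C$ and $c$ we denote positive constants which may change from line to line.

\section{Proofs of Theorems~\ref{thm-pre} and~\ref{thm-II}} \label{sec-ex}

We begin with a variant of the Cauchy--Kovalevskaya theorem. Its proof follows
Nagumo's method, cf.~\cite{W}.

\begin{lemma} \label{lem-CK}
There exists $\eta_0>0$ with the following property. Let $m\in C([0,x_0])$ be
positive and $\eta:=\int_0^{x_0}m\,dx\leq\eta_0$. Let the vectors
$Y_0(x,t),F(x,x',t,Y)\in\C^2$ and the matrices $K(x,x',t)$ be continuous for
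$0\leq x'\leq x\leq x_0$, $|t|<2$, $|Y|<2$, and holomorphic in $(t,Y)$. Assume
$|Y_0|\leq1/2$ and $|K|+|F|\leq m(x')$. Then the successive approximations for
\begin{equation} \label{Volt}
Y(x,t)=Y_0(x,t)+\int_0^x\bigl(KY_t(x',t)+F(x,x',t,Y(x',t))\bigr)\,dx',
\end{equation}
started at $Y_0$, converge uniformly on $[0,x_0]\times\{|t|<1/2\}$ to a solution
with $|Y|\leq1$.
\end{lemma}

\begin{proof}
Set $d(x,t):=1-|t|-\frac1{2\eta}\int_0^xm\,dx'$. Consider continuous functions $Z$ on
$\{d>0\}$, holomorphic in $t$, with the norm $\|Z\|=\sup(|Z|+d^{1/2}|Z_t|)$.
Cauchy's estimate gives $|Z_{tt}|\leq C\|Z\|d^{-3/2}$. It also bounds the first
and second derivatives of $K$ and $F$ in $(t,Y)$ by $Cm(x')$ for $|t|,|Y|\leq1$.
Moreover,
$$\int_0^xm\,d^{-1/2}dx'\leq4\eta,\qquad
\int_0^xm\,d^{-3/2}dx'\leq4\eta\,d(x,t)^{-1/2}.$$
Hence, on the ball $\|Y-Y_0\|\leq1/2$, the integral operator in \eqref{Volt} is
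bounded by $C\eta$ and has Lipschitz constant at most $C\eta$. The contraction
principle applies.
\end{proof}

\begin{lemma} \label{lem-in}
Let $0<\theta<\pi\beta_*/2$ and $\delta>0$. There exist $S,R,\eps,c>0$ with the
following property. Let $\ell$ be holomorphic in an open set $O\subset\C$, real on
$O\cap\R$, and
$$|\arg(\ell-S-1)|\leq\theta,\qquad|\ell'|\leq\eps\qquad\hbox{in }O.$$
Set $O':=\{t:\operatorname{dist}(t,\C\setminus O)>4R\}$. Then there exists a
positive radially decreasing solution $u$ for $r\leq1$, $t\in O'\cap\R$, with
$u(0,t)=e^{\alpha\ell(t)}$. The values of $(w,w_s)$ at $r=1$ extend holomorphically
to $O'$, where their modulus is at most $\delta e^{-c|\ell-S|}$.
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. We choose, in this order, $S$ large,
$\delta_1>0$ small, $R$ large and $\eps$ small.

First we look for $u=e^{\alpha\ell}(U_1(z)+f(z,t))$, where $z=e^\ell r\in[0,e^S]$
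and $f(0,t)=0$. The equation becomes
$$\begin{aligned}
\Delta_zf+pU_1^{p-1}f&=e^{-2\ell}\bigl(f_t+\ell'(\alpha+z\partial_z)(U_1+f)\bigr)\\
&\quad-\bigl((U_1+f)^p-U_1^p-pU_1^{p-1}f\bigr),
\end{aligned}$$
and we consider it for real $z$ and complex $t$. By variation of constants,
$(f,zf_z)$ is the integral over $z'\in(0,z)$ of the right-hand side against a
continuous kernel of size $O(z')$. Let $t_*$ have distance more than $2R$ from
$\C\setminus O$. In the variables $(t-t_*)/R$ and $Y=(f,zf_z)/\delta_1$ we obtain
\eqref{Volt} with $Y_0=0$ and $m=C(S)(1/R+\delta_1+\eps/\delta_1)$.
So Lemma~\ref{lem-CK} yields a solution near $t_*$ with $|(f,zf_z)|\leq\delta_1$.
The successive approximations do not depend on $t_*$ and are real for real $t$.
Hence the local solutions fit together and are real for real $t$. For such $t$ we
have $U_1+f>0$ and $\Delta_z(U_1+f)<0$, so that $u$ is radially decreasing.

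Let $Y^0(t)$ be the value of $(w,w_s)$ at $z=e^S$, where $w=z^\alpha(U_1+f)-L$.
It is as small as we wish, by the choice of $S$ and $\delta_1$. Put $h:=\ell-S$ and
$s=-(1-x)h(t)$, $x\in[0,1]$. Equation \eqref{eqw} for $Y=(Y_1,Y_2)=(w,w_s)$ reads
$$Y_x=h{\mathbf A}Y+h\Bigl(0,\ e^{-2(1-x)h}
\bigl(\partial_tY_1+(1-x)\ell'Y_2\bigr)-{\mathcal N}(Y_1)\Bigr),$$
where the constant matrix ${\mathbf A}$ has the eigenvalues $-\mu,-\bar\mu$.
We solve this system with $Y(0,t)=Y^0(t)$.
Let $t_*\in O'$ and $H:=|h(t_*)|\geq1$. If $|t-t_*|<2R$ then $H/2\leq|h|\leq2H$.
Since $\theta+\arg\mu<\pi/2$, we have
$$|e^{xh{\mathbf A}}|+|e^{-2xh}|\leq Ce^{-cHx}\qquad\hbox{for }x\geq0,$$
where $c,C$ depend only on $n,p,\theta$. By Duhamel's formula,
$e^{cHx}Y/\delta$ solves an equation of the form \eqref{Volt}, with $|Y_0|\leq1/2$ and
$$m(x)=CH\bigl(\delta e^{-cHx}+(1/R+\eps)e^{-cH(1-x)}\bigr).$$
The integral of $m$ is small, uniformly in $H$. Lemma~\ref{lem-CK} gives a
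solution with $|Y|\leq\delta e^{-cHx}$, and again the local solutions fit together.
For real $t$ the change of variables is real, so we have continued $u$ up to $r=1$.
The continuation is positive and decreasing because $w$ and $w_s$ are small.
\end{proof}

\begin{lemma} \label{lem-out}
Let $\theta_1\in(\pi/2,\pi)$. There exists $C>0$ such that the following holds
for all small $\delta>0$ and all $R_1\geq1$. Let $g_0,g_1$ be holomorphic and bounded
by $\delta$ in $\{|t|>R_1,\ |\arg t|<\theta_1\}$, and real for real $t$. Then
\eqref{eqw} has a real solution for $s\geq0$, $t\geq8R_1$, such that
$(w,w_s)=(g_0,g_1)$ at $s=0$ and
$$|w|+|w_s|\leq C\delta e^{-3\sigma s/4}.$$
\end{lemma}

\begin{proof}
Set $t_1:=4R_1$ and $\nu:=\min(\sigma,1)/8$. Let $X$ be the space of bounded
continuous functions on $\{\Re t\geq t_1\}$ which are holomorphic in the interior
and satisfy
$$[f]^2:=\int_\R\int_\R
\frac{|f(t_1+i\tau+ih)-f(t_1+i\tau)|^2}{|h|^{2+2\nu}}\,d\tau\,dh<\infty.$$
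With the norm $\|f\|=\sup|f|+[f]$, it is a Banach algebra.
If $|f|+|tf'|\leq C\delta$ in the half-plane, then the integral of the numerator
in $\tau$ is at most $C\delta^2\min(h^2,|h|)$, hence $\|f\|\leq C\delta$.
By Cauchy's estimates this applies to $g_j$, $g_j'$ and $tg_j'$, $j=0,1$.

Let $\hat f(\zeta)$ be the Fourier transform of $f\in X$ on the line $\Re t=t_1$,
normalized so that the frequency $\zeta$ corresponds to $e^{-\zeta(t-t_1)}$.
It is supported in $[0,\infty)$, and
$[f]^2=c\int_0^\infty\zeta^{1+2\nu}|\hat f|^2d\zeta$.
For $0\leq s'\leq s$ and $\zeta\geq0$, let $m_0(s,s';\zeta)$ and $m_1(s,s';\zeta)$
solve
$$m_{ss}+(\omega^2+\zeta e^{2s})m=0$$
with the data $(1,0)$ and $(0,1)$ at $s=s'$, respectively.
The quantity $m^2+m_s^2/(\omega^2+\zeta e^{2s})$ is nonincreasing in $s$, hence
$|m_j|\leq C$. By variation of constants,
$$|m_j(s,s';\zeta)-m_j(s,s';0)|\leq C\min(1,\zeta e^{2s}).$$
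Define operators $T_j(s,s')$ on $X$ by
$$T_jf(t):=m_j|_{\zeta=0}\,f(t)
+\int_0^\infty\bigl(m_j-m_j|_{\zeta=0}\bigr)\hat f(\zeta)e^{-\zeta(t-t_1)}d\zeta.$$
Then $[T_jf]\leq C[f]$, and the Cauchy--Schwarz inequality bounds the last integral
by $Ce^{2\nu s}[f]$. Thus $\|T_j(s,s')\|\leq Ce^{\sigma s/4}$.

In terms of $\phi=e^{\sigma s}w$, equation \eqref{eqw} is
$\phi_{ss}+\omega^2\phi-e^{2s}\phi_t=-e^{\sigma s}{\mathcal N}(w)$. We therefore solve
$$e^{\sigma s}w(s)=T_0(s,0)g_0+T_1(s,0)(g_1+\sigma g_0)
-\int_0^sT_1(s,s')e^{\sigma s'}{\mathcal N}(w(s'))\,ds'.$$
Since ${\mathcal N}$ is a convergent power series starting with a quadratic term,
this is a contraction in the ball $\sup_se^{3\sigma s/4}\|w(s)\|\leq C\delta$ of
$C([0,\infty),X)$. The derivatives of $m_j$ in $s$ grow at most polynomially in
$\zeta$, so the fixed point is a classical solution for $\Re t>t_1$. It is real for
real $t$.

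It remains to estimate $w_s$. By scaling invariance, $\tilde w:=w_s+2tw_t$ solves
the linearization of \eqref{eqw} at $w$. Its data at $s=0$ are $g_1+2tg_0'$ and
$w_{ss}+2tg_1'$, and by \eqref{eqw} their norms in $X$ are at most $C\delta$.
The same contraction argument gives a solution of this linear problem which is
bounded by $C\delta e^{-3\sigma s/4}$. For real $t$ it coincides with $\tilde w$, by
uniqueness in the lateral Cauchy problem for linear parabolic equations
(see \cite{SS}). Finally, for real $t\geq2t_1$, Cauchy's estimate gives
$|tw_t|\leq2\|w(s)\|$.
\end{proof}

We will use the fact that a positive radial solution is determined by $u(0,\cdot)$.
Indeed, it is analytic in $x$, and the equation determines its Taylor coefficients
at the origin recursively.

\begin{proof}[Proof of Theorem~\ref{thm-pre}]
Set $\ell:=g/\alpha$, and fix $\theta_1\in(\pi/2,\theta_0)$ and a small $\delta>0$.
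The scaling $u\mapsto\rho^\alpha u(\rho x,\rho^2t)$ replaces $\ell(t)$ by
$\ell(\rho^2t)+\log\rho$. Hence we may assume that Lemma~\ref{lem-in} applies in
$O=\{|t|>R_0,\ |\arg t|<\theta_0\}$, with a larger $R_0$.
Lemma~\ref{lem-out} continues the resulting solution to all $r\geq1$, for $t\geq t_0$.
It is positive and radially decreasing, $u(0,t)=e^{g(t)}$, and $u/U_*\to1$ as
$r\to\infty$. We shift the time by $t_0$.

Let $t_k\to\infty$ and $a_k:=a(t_k)$. Since $g$ is bounded below and $g'\to0$, the
maxima of the solutions $a_k^{-1}u(a_k^{-1/\alpha}x,t_k+a_k^{1-p}t)$ tend to $1$,
locally uniformly in $t$. Any limit of these solutions equals $1$ at the origin for
all $t$, hence it is $U_1$. By radial monotonicity, the convergence is uniform in $x$.

As $\delta$ is small, $pu^{p-1}\geq((n-2)^2/4+\omega^2/2)r^{-2}$ for $r\geq1$.
The Laplacian with the latter potential has a positive principal Dirichlet
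eigenvalue in some annulus $\{1<r<R_2\}$. Let $\varphi>0$ be the eigenfunction.
If the solution $\tilde u$ with data $\tilde u_0$ were global, then by convexity
$\int(\tilde u-u)\varphi\,dx$ would grow exponentially. But the integral of a global
positive solution over a ball is bounded in time, by Kaplan's argument
(see \cite[Section~17]{SPP}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-II}]
We take $0$ as the blow-up time and set $\ell(t):=1/(\alpha t^2)$. Let $t_*<0$ be
close to zero, $r_1:=|t_*|^{7/4}$, and let $\eps_1>0$ be a small constant. In the
disc $|t-t_*|<4\eps_1|t_*|$ the argument of $\ell$ is small and
$r_1^2\ell'=O(|t_*|^{1/2})$. So Lemma~\ref{lem-in}, rescaled by $r_1$, gives a
solution for $r\leq r_1$. Set $\psi:=r^{(n-1)/2}(u-U_*)$. The values
$\psi_0,\psi_1$ of $\psi,\psi_r$ at $r=r_1$ are holomorphic and bounded by
$\exp(-c/t_*^2)$ for $|t-t_*|<2\eps_1|t_*|$.

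Let $I$ be the interval $|t-t_*|\leq\eps_1|t_*|$ and
$$\|f\|_\rho:=\sum_{k\geq0}\frac{\rho^{2k}}{(2k)!}\sup_I|f^{(k)}|,\qquad
T_j(x):=\sum_{k\geq0}\frac{x^{2k+j}}{(2k+j)!}\partial_t^k,\quad j=0,1.$$
These norms are submultiplicative, since $\binom kl\leq\binom{2k}{2l}$, and
$\|T_j(x)f\|_\rho\leq x^j\|f\|_{\rho+x}$. Cauchy's estimates give
$\|\psi_j\|_2\leq\exp(-c/t_*^2+C/|t_*|)$.
For $r_1\leq r\leq1$ the equation has the form $\psi_{rr}=\psi_t+H(r,\psi)$. Here
$H(r,0)=0$, and $H(r,\cdot)$ has Lipschitz constant $Cr_1^{-2}$ on the ball
$\|\psi\|_\rho\leq r_1^n$. Hence
$$\psi(r)=T_0(r-r_1)\psi_0+T_1(r-r_1)\psi_1+\int_{r_1}^rT_1(r-r')H(r',\psi(r'))\,dr'$$
can be solved by contraction in the norm $\sup_re^{-Kr/r_1}\|\psi(r)\|_{2-r}$, with
$K$ a large constant. Since $1/r_1=o(t_*^{-2})$, we obtain
$\|\psi(r)\|_1+|\psi_r|\leq\exp(-c/t_*^2)$ for $r_1\leq r\leq1$.

The solutions belonging to different $t_*$ have the same values at the origin, so
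they fit together. The last estimate shows that $u$ is positive and decreasing, and
that $u(1,t)-U_*(1)$ and all its derivatives tend to zero as $t\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}} \label{sec-up}

In this section $u$ is a global positive radial solution of \eqref{Fuj},
$y:=u-U_*$ and $w=r^\alpha y$. We use three known results.

First, there exists $C=C(n,p)$ such that
\begin{equation} \label{univ}
u\leq C(r^{-1}+t^{-1/2})^\alpha,\qquad |u_r|\leq C(r^{-1}+t^{-1/2})^{\alpha+1},
\end{equation}
see \cite{PQ}, and \cite{MM04} for earlier estimates of this kind.

Second, for $0<\rho^2<T$ set $\psi_{T,\rho}(\xi):=\rho^\alpha u(\rho\xi,T-\rho^2)$ and
$${\mathcal E}(T,\rho):=\int_{\R^n}\Bigl(\frac{|\nabla\psi_{T,\rho}|^2}2
+\frac{\psi_{T,\rho}^2}{2(p-1)}-\frac{\psi_{T,\rho}^{p+1}}{p+1}\Bigr)e^{-|\xi|^2/4}d\xi.$$
Then ${\mathcal E}\geq0$ and
\begin{equation} \label{GK}
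\partial_\rho{\mathcal E}=\frac\rho2\int|\partial_\rho\psi_{T,\rho}|^2e^{-|\xi|^2/4}d\xi,
\qquad\int\psi_{T,\rho}^2e^{-|\xi|^2/4}d\xi\leq C{\mathcal E}^{2/(p+1)},
\end{equation}
see \cite{GK} or \cite[Section~23]{SPP}.

Third, $U_*$ is the only unbounded positive solution of
\begin{equation} \label{prof}
\psi''+\Bigl(\frac{n-1}r-\frac r2\Bigr)\psi'-\frac\psi{p-1}+\psi^p=0,\qquad r>0,
\end{equation}
see \cite[Theorem~1.2]{Mi10} or \cite[Theorem~1]{Quniq}.

The next two lemmas contain the tools for comparing $u$ with $U_*$. We will assume
that
\begin{equation} \label{H}
\rho^2\leq t_0/2,\qquad
\|u(\cdot,t)\|_\infty\geq\lambda^{-\alpha}\quad\hbox{for }|t-t_0|\leq\rho^2.
\end{equation}

\begin{lemma} \label{lem-qual}
Given $\delta>0$, there exists $K=K(\delta,n,p)$ such that \eqref{H} implies
$|w(r,t_0)|\leq\delta$ for $K\lambda\leq r\leq\rho/K$.
\end{lemma}

\begin{proof}
Consider a sequence of solutions satisfying \eqref{H}, and radii $r$ with
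$\lambda\ll r\ll\rho$. We omit the index, and $\ll$ means that the ratio tends to
zero. We have to show that $w(r,t_0)\to0$. Set $T:=t_0+r^2$.
By \eqref{univ} and $2\alpha+2<n$, all the energies below are bounded, and they
pass to the limit under convergence in $C^1_{loc}(\R^n\setminus\{0\})$.

We claim that $\psi_{T,\varrho}\to U_*$ in this sense whenever
\begin{equation} \label{good}
\lambda\ll\varrho\ll\rho\qquad\hbox{and}\qquad
{\mathcal E}(T,2\varrho)-{\mathcal E}(T,\varrho)\to0.
\end{equation}
By \eqref{univ} and \eqref{GK}, a subsequence of
$\varrho^\alpha u(\varrho x,T+\varrho^2t)$ converges for $x\neq0$ and $t\in[-4,-1]$
to a self-similar solution, whose profile $\psi\geq0$ solves \eqref{prof}.
It suffices to show that $\psi$ is unbounded.

Put $\lambda(t):=\|u(\cdot,t)\|_\infty^{-1/\alpha}$. Start at $t'=T-2\varrho^2$, and
replace $t'$ by a time $t\in[t'-\lambda(t')^2,t']$ with $\lambda(t)<\lambda(t')/2$
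as long as there is one. This stops after finitely many steps, at a time
$t'=T-2\varrho^2+O(\lambda^2)$. Parabolic gradient estimates and \eqref{univ} then
give $u(\cdot,t')\geq\lambda(t')^{-\alpha}/2$ on a ball of radius $c\lambda(t')$
contained in $\{|x|\leq C\lambda(t')\}$. Let $T':=t'+\lambda(t')^2$.
By \eqref{GK}, for each fixed $\eps\in(0,1)$ we eventually have
$${\mathcal E}(T',\eps\varrho)\geq{\mathcal E}(T',\lambda(t'))\geq c.$$
If $\psi$ were bounded, the limit of the left-hand side would tend to zero as
$\eps\to0$. This proves the claim.

Since ${\mathcal E}(T,\cdot)$ is bounded and monotone, there are scales
$\varrho^-\ll r\ll\varrho^+$ satisfying \eqref{good}. Both energies
${\mathcal E}(T,\varrho^\pm)$ tend to that of $U_*$. By monotonicity, \eqref{good}
holds for $\varrho=r$ as well, hence $w(r,t_0)\to0$.
\end{proof}

Given a smooth function $\Phi(r,t)$, we write $\av f:=\int_{\R^n}fe^{2\Phi}dx$ and
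\begin{equation} \label{AB}
A:=2\Phi_r,\qquad B:=\Phi_t+\frac12\Bigl(A^2-A_r+\frac{n-1}rA\Bigr).
\end{equation}

\begin{lemma} \label{lem-id}
Let $G(r,v)=r^{-2\alpha-2}\Gamma(r^\alpha v)$ with $\Gamma\in C^1$,
$\Gamma(0)=\Gamma'(0)=0$. Let $v(r,t)$ be smooth for $r>0$, vanish for large $r$,
and solve $v_t=\Delta v+G_v+F$. Assume that near the origin either $v=0$, or $v+U_*$
and $\Phi$ are smooth functions of $(x,t)$. Set
$$E:=\av{\tfrac12v_r^2-G-\tfrac12Bv^2},\qquad M:=v_t+Av_r+Bv.$$
Then
\begin{equation} \label{id}
\begin{aligned}
E'=\Bigl\langle&-M^2+FM-\Bigl(\frac{B_t-\Delta B}2+BA_r\Bigr)v^2\\
&-2\Bigl(A_r-\frac Ar\Bigr)G+\Bigl(B-\frac{\alpha A}r\Bigr)(vG_v-2G)\Bigr\rangle.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Put $\tilde G:=G+Bv^2/2$, $\tilde A:=A+(n-1)/r$ and
${\mathcal D}:=\partial_r^2+\tilde A\partial_r$. Then $M-F={\mathcal D}v+\tilde G_v$.
All boundary terms at the origin below are $O(r^{2\sigma})$, so they vanish.
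Integrating by parts and writing $v_t=M-(Av_r+Bv)$, we obtain
$$E'=\av{-M^2+FM+(Av_r+Bv)({\mathcal D}v+\tilde G_v)
+\Phi_t(v_r^2-2\tilde G)-\tfrac12B_tv^2}.$$
Further integrations by parts give
$$\begin{gathered}
\av{Av_r{\mathcal D}v}=\tfrac12\av{(A\tilde A-A_r)v_r^2},\qquad
\av{Bv{\mathcal D}v}=\av{-Bv_r^2+\tfrac12v^2{\mathcal D}B},\\
\av{Av_r\tilde G_v}=-\av{(A_r+A\tilde A)\tilde G+A\tilde G_r},
\end{gathered}$$
where $\tilde G_r$ is the derivative at fixed $v$. By \eqref{AB} the terms with $v_r^2$
cancel, and the terms with $\tilde G$ add up to
$$B(vG_v-2G)-2A_rG-AG_r-\bigl(BA_r+\tfrac12AB_r\bigr)v^2.$$
It remains to use $rG_r=\alpha(vG_v-2G)-2G$.
\end{proof}

\begin{lemma} \label{lem-quant}
There exists $c=c(n,p)>0$ such that, if \eqref{H} holds with $\lambda=\rho e^{-l}$
and $l\geq1/c$, then
$$(|w|+r|w_r|)(r,t_0)\leq e^{-cl}\qquad\hbox{for }\ e^{-cl}\leq r/\rho\leq c\sqrt l.$$
\end{lemma}

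\begin{proof}
After a scaling and a time shift we have $\rho=1$ and $t_0=0$.
By \eqref{univ}, $u\leq C(1+r^{-\alpha})$ for $|t|\leq1$. We first show that for each
$j\geq1$ there exists $C_j$ such that
\begin{equation} \label{three}
|w|\leq C_j\varpi,\qquad
\varpi:=\Bigl(\frac\lambda r\Bigr)^{\sigma/2}+\Bigl(\frac{r^2}{1-|t|}\Bigr)^j,
\qquad 0<r\leq2,\ |t|<1.
\end{equation}
Otherwise the (finite) suprema of $|w|/\varpi$ tend to infinity along a sequence of
solutions. Let $(r_k,t_k)$ be points where half of the supremum is exceeded.
Since $w$ is bounded, $\lambda_k\ll r_k\ll\sqrt{1-|t_k|}$. By Lemma~\ref{lem-qual},
a subsequence of $w(r_kr,t_k+r_k^2t)/w(r_k,t_k)$ converges to a solution
$\tilde w\not\equiv0$ of \eqref{eqw} with ${\mathcal N}=0$. It is defined for all
$r>0$, $t\in\R$, and $|\tilde w|\leq C(r^{-\sigma/2}+r^{2j})$.

Let $\phi$ be the convolution in $t$ of $r^\sigma\tilde w$ with a Schwartz function
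whose Fourier transform has compact support. Then
$\phi_{ss}+\omega^2\phi=e^{2s}\phi_t$, and $\sup_t|\phi_t|\leq C\sup_t|\phi|$ by
Bernstein's inequality. Also $\sup_t(|\phi|+|\phi_s|)\to0$ as $s\to-\infty$.
Gronwall's lemma gives $\phi=0$. Hence $\tilde w=0$, and this contradiction proves
\eqref{three}.

Next let $j$ be a large constant. Define $r_0$, $\nu$ and $R$ by
$$(\lambda/r_0)^{\sigma/2}=r_0^{2j},\qquad r_0=e^{-8\nu},\qquad R^2=\nu/j.$$
Thus $\nu$ is a fixed multiple of $l$, and $\nu\geq j$ for large $l$. Set
$$\Phi:=-j\log r+\nu\Psi,\qquad\Psi:=(2-r/R)^2-48t^2,\qquad 0<r\leq R,\ |t|\leq1/3.$$
Here $-A\geq2j/r+4\nu/R$ and $A_r=2j/r^2+4j$. It follows that
$$B=\tfrac12A^2(1+O(1/j)),\qquad |B_t|+|\Delta B|\leq CA^2A_r/j,$$
with constants independent of $j$. Hence
$\frac12(B_t-\Delta B)+BA_r\geq j^3(1+r^{-4})$. Integrating \eqref{id} with $G=0$ in
time, we obtain for compactly supported $v$
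\begin{equation} \label{Carl}
j^3\int\av{(1+r^{-4})v^2}\,dt\leq\int\av{(v_t-\Delta v)^2}\,dt.
\end{equation}

Take $v=\chi y$, where the cut-off function $\chi$ is supported in
$\{r_0<r<R,\ |t|<1/3\}$ and equals one in $\{2r_0\leq r\leq3R/4,\ |t|\leq1/4\}$.
Since $|y_t-\Delta y|\leq C(1+r^{-2})|y|$, we can fix $j\geq n+2$ so large that
$\chi(y_t-\Delta y)$ is absorbed by the left-hand side of \eqref{Carl}.
By \eqref{three} and interior estimates, $|w|+r|w_r|\leq Cr^{2j}$ for
$r_0\leq r\leq1$. So the terms with derivatives of $\chi$ contribute at most
$Cr_0e^{8\nu}=C$ in the region $r\leq2r_0$. On the rest of their support
$\Psi\leq25/16$, and they contribute at most $CR^ne^{25\nu/8}$.
On the other hand, $\Psi\geq2$ for $r\leq R/2$, $|t|\leq1/14$. Therefore
$$\int_{|t|<1/14}\int_{2r_0<|x|<R/2}y^2r^{-2j}\,dx\,dt\leq CR^ne^{-7\nu/8},$$
and interior parabolic estimates conclude the proof.
\end{proof}

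We now construct the weight which detects $\beta_*$. Assume that $\Gamma$ corresponds
to our nonlinearity, so that $G=\frac12Vv^2$ up to cubic terms. Then the coefficient of
$-v^2$ in \eqref{id} is
$$Q:=\frac{B_t-\Delta B}2+BA_r+\Bigl(A_r-\frac Ar\Bigr)V.$$
We need $Q$ to be essentially positive. Since $w$ is not small at the origin, we also
need the coefficients $A_r-A/r$ and $B-\alpha A/r$ to vanish there. Set
$$J(z):=z^{i\omega}\sum_{k\geq0}\frac{(-\bar\mu z^2/4)^k}{k!\,(1+i\omega)_k},\qquad
W(z):=z^{1-n/2}J(z),$$
$$\Omega(z):=1+\int_0^z|J(\zeta)|^2\zeta\,d\zeta,\qquad\gamma:=\Im\sqrt\mu>0.$$
Then $J$ is a multiple of the Bessel function $J_{i\omega}(\sqrt{\bar\mu}\,z)$,
$\Omega$ is smooth and even, and
\begin{equation} \label{eqW}
\Delta W+VW+\bar\mu W=0\qquad\hbox{for }z>0.
\end{equation}
Let $A_0,B_0,Q_0$ denote the functions $A,B,Q$ which belong to the weight
$\sigma t-\frac12\log\Omega(z)$, with $z$ in place of $r$. Thus
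$$A_0=-\frac{\Omega'}\Omega,\qquad
B_0=\sigma+\frac{\Omega''}{2\Omega}+\frac{n-1}{2z}A_0.$$

\begin{lemma} \label{lem-layer}
We have $Q_0=0$, $\Im(W'/W)=\omega/|A_0|$, and
\begin{equation} \label{eqW2}
\Delta W+A_0W'+(V+B_0)W=0.
\end{equation}
As $z\to0$, $A_0=-z+O(z^3)$ and $B_0=-\alpha+O(z^2)$. The function
$\Theta(z):=\gamma z-\frac12\log\Omega(z)$ is bounded, and
$\Theta^{(k)}(z)=O(z^{-1-k})$ as $z\to\infty$ for all $k\geq1$.
\end{lemma}

\begin{proof}
By \eqref{eqW}, $z^{n-1}\Im(\overline WW')$ has the derivative
$\omega z^{n-1}|W|^2=\omega\Omega'$, and it tends to $\omega$ as $z\to0$. So it equals
$\omega\Omega$. In particular $W\ne0$, and
$$\Im\frac{W'}W=\frac{\omega\Omega}{\Omega'},\qquad
\Re\frac{W'}W=\frac{\Omega''}{2\Omega'}-\frac{n-1}{2z}.$$
These formulas give $A_0W'+B_0W=\bar\mu W$, hence \eqref{eqW2}.

Apply $\Delta+V+\bar\mu$ to $A_0W'+B_0W$ and eliminate $W''$ by \eqref{eqW2}. The
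result is $-2Q_0W+kW'=0$ with a real function $k$. As $W'/W$ is not real, $Q_0=0$.

The behavior at zero follows from $\Omega=1+z^2/2+O(z^4)$. Hankel's expansion of
the Bessel function, which may be differentiated term by term, gives
$\Omega\sim e^{2\gamma z}(c_0+c_1/z+\dots)$ with $c_0>0$. This proves the last
assertion.
\end{proof}

\begin{lemma} \label{lem-HJ}
Let $\beta\in(\beta_*,1)$ and $b:=(1+\beta)/2$. There exist $\eps,\eta_1>0$ and a
smooth decreasing function $f$ on $[0,\eta_1+1]$ such that $f(0)=\sigma/\beta$,
$f'(0)=-\gamma$, $f(\eta_1)\leq-1$, and
\begin{equation} \label{eqf}
(\beta-1)D-b\eta D'+4Df''=2\eps,\quad\hbox{where }\ D:=\beta f-b\eta f'+2f'^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $q$ be the complex solution of
$$(2q+b\eta)q'+(1-b)q=0,\qquad q(0)=i\sqrt{\bar\mu}.$$
Then $\theta:=\arg q(0)=\frac\pi4(1+\beta_*)$. As long as $q$ stays in the open first
quadrant, the product $q^b(\eta+2q)^{1-b}$ is constant and
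$0<\arg(\eta+2q)\leq\arg q$. Hence
$$\theta\leq\arg q\leq\frac\theta b=\frac\pi2\,\frac{1+\beta_*}{1+\beta}<\frac\pi2,
\qquad c(1+\eta)^{-(1-b)/b}\leq|q|\leq C.$$
This is the only place where $\beta>\beta_*$ is used. It follows that $q$ exists for all
$\eta\geq0$, $\Re q>0$, and $\int_0^\infty\Re q\,d\eta=\infty$ because $b>1/2$.

Set $F(\eta):=\bar\mu/\beta-\int_0^\eta q$. Then $\beta F+b\eta q+q^2$ vanishes at
zero and has zero derivative. So for $f_0:=\Re F$ we have $D=|q|^2$, and the
left-hand side of \eqref{eqf} equals
$$-2|q|^2\Re\Bigl(1-b+(b\eta+2q)\frac{q'}q\Bigr)=0.$$
Also $f_0(0)=\sigma/\beta$, $f_0'(0)=-\gamma$, $f_0'<0$, and $f_0(\eta_1)=-2$ for some
$\eta_1$. Now \eqref{eqf} is a second order equation for $f$, in which the coefficient
of $f''$ is $4D+b\eta(b\eta-4f')$. This coefficient is positive along $f_0$. The
assertion follows for small $\eps$ by continuous dependence.
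\end{proof}

Fix $\beta$, $\eps$, $\eta_1$ and $f$ as in Lemma~\ref{lem-HJ}. For a large parameter
$\Lambda$ and $t\geq1$, set
$$N:=\Lambda t^\beta,\qquad\kappa:=\sqrt{N/t},\qquad z:=\kappa r,\qquad\eta:=z/N.$$
Let $\chi_0$ be smooth, with $\chi_0(z)=0$ for $z\leq1$ and $\chi_0(z)=1$ for $z\geq2$.
For $\eta\leq\eta_1+1$ we define
\begin{equation} \label{Phi}
\Phi:=\frac\sigma\beta N-\frac12\log\Omega(z)
+\chi_0(z)N\bigl(f(\eta)-f(0)-f'(0)\eta\bigr).
\end{equation}
From now on $A,B,Q$ and $\av\cdot$ refer to this weight. Constants do not depend on
$\Lambda$ or $t$.

\begin{lemma} \label{lem-Phi}
We have $\Phi\leq\sigma N/\beta+C$, and $\Phi\leq-N+C$ for $\eta\geq\eta_1$. Moreover,
\begin{gather}
|A_r-A/r|+|B-\alpha A/r|\leq C\kappa^2\min(z^2,1),\qquad|B|\leq C\kappa^2,
\label{coef}\\
Q\geq\frac{\kappa^4}N\Bigl(\eps-\frac C{1+z}\Bigr).\label{Qpos}
\end{gather}
For $z$ in any bounded interval,
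\begin{equation} \label{loc}
\begin{gathered}
\Phi=\sigma N/\beta-\tfrac12\log\Omega+O(1/N),\\
A=\kappa\bigl(A_0+O(z/N)\bigr),\qquad B=\kappa^2\bigl(B_0+O(z^2/N)\bigr).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Notice that $N'=\beta\kappa^2$, $1/t=\kappa^2/N$, $tz_t=(b-1)z$ and
$t\eta_t=-b\eta$. For $z\leq1$ we have exactly
$$A=\kappa A_0,\qquad B=\kappa^2\Bigl(B_0+\frac{b-1}{2N}zA_0\Bigr).$$
For bounded $z$, the last term in \eqref{Phi} is $O(1/N)$, and so are its derivatives
under $\partial_z$ and $t\partial_t$. This gives \eqref{loc}. By
Lemma~\ref{lem-layer} it also gives \eqref{coef} and $Q=O(\kappa^4/N)$ for $z\leq2$.

For $z\geq2$ we have $\Phi=Nf(\eta)+\Theta(z)$, which yields the bounds for $\Phi$.
From \eqref{AB} and $2\leq z\leq CN$ we obtain
$$\begin{aligned}
A/\kappa&=A_0+2\bigl(f'(\eta)-f'(0)\bigr),\\
B/\kappa^2&=B_0+D(\eta)-D(0)+O(1/N)=D(\eta)+O(1/z).
\end{aligned}$$
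The remainders keep their bounds under repeated application of $z\partial_z$ and
$t\partial_t$. This proves \eqref{coef}. Since $A_0'=O(z^{-3})$, it also shows that,
up to errors $O(1/(Nz))$,
$$\begin{aligned}
\kappa^{-4}B_t&=\bigl((\beta-1)D-b\eta D'\bigr)/N,\qquad&
\kappa^{-4}\Delta B&=\Delta_zB_0,\\
\kappa^{-4}BA_r&=B_0A_0'+2Df''/N,&
\kappa^{-4}(A_r-A/r)V(r)&=(A_0'-A_0/z)V(z).
\end{aligned}$$
Now $Q_0=0$ and \eqref{eqf} imply $\kappa^{-4}Q=\eps/N+O(1/(Nz))$.
\end{proof}

The next lemma controls the region of bounded $z$, including the core where $u$ is
not close to $U_*$.

\begin{lemma} \label{lem-Hardy}
There exists $C>0$ with the following property. For each large $Z'$ there exists
$\delta>0$ such that, if at some time $N\geq1/\delta$ and $|w|\leq\delta$ for
$1\leq z\leq Z'$, then at this time
$$\av{1_{\{z<Z\}}y^2}\leq CZ\Bigl\langle1_{\{z<Z'\}}
\Bigl(\frac{y^2}{Z'}+\frac{Z'M^2}{\kappa^4}\Bigr)\Bigr\rangle
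\qquad\hbox{for all }Z\in(0,Z'],$$
where $M=y_t+Ay_r+By$.
\end{lemma}

\begin{proof}
We regard $y$ as a function of $z\in(0,Z']$. There $r\leq\sqrt t$, so $|w|\leq C$ by
\eqref{univ}. By \eqref{loc}, the measure $e^{2\Phi}dx$ is comparable to a multiple of
$$d\nu:=z^{n-1}\Omega^{-1}dz=|A_0||W|^{-2}dz.$$
Set $I_y:=\int_0^{Z'}y^2d\nu$, $I_M:=\kappa^{-4}\int_0^{Z'}M^2d\nu$ and
$\Pi:=I_y/Z'+Z'I_M$. It suffices to prove that
\begin{equation} \label{point}
y^2z^{n-1}/\Omega\leq C\Pi\qquad\hbox{for }0<z\leq Z'.
\end{equation}

The equation for $y$ and \eqref{loc} give
$$\begin{gathered}
\Delta_zy+A_0y'+(V+B_0)y=\kappa^{-2}M+e,\\
|e|\leq C|w||y|z^{-2}+C(Z')N^{-1}(|y|+z|y'|).
\end{gathered}$$
Define $P(z)\in\C$ by $y=\Re(PW)$ and $y'=\Re(PW')$. By \eqref{eqW2} we have
$\Re(P'W)=0$ and $\Re(P'W')=\kappa^{-2}M+e$. Recall that
$\Im(W'/W)=\omega/|A_0|$, and notice that $|A_0|$ is comparable to $\min(z,1)$. Hence
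\begin{equation} \label{eqP}
|P'|\leq\frac{|A_0||M|}{\omega\kappa^2|W|}
+\Bigl(\frac{C|w|}z+\frac{C(Z')}N\Bigr)|P|.
\end{equation}
The integral of the first term over $(0,Z')$ is at most $C\sqrt{Z'I_M}$. Therefore
$$|P(z)-P(1)|\leq C(Z')\delta|P(1)|+C\sqrt{Z'I_M}\qquad\hbox{for }1\leq z\leq Z'.$$
On this interval $\arg W$ increases at a rate bounded above and below. Hence
$I_y\geq cZ'|P(1)|^2-CZ'\sup_{[1,Z']}|P-P(1)|^2$. For small $\delta$ we obtain
$|P|^2\leq C\Pi$ on $[1,Z']$, which proves \eqref{point} there.

Fix a small constant $\delta_0\in(0,L)$ and assume $\delta<\delta_0$. Since $w\to-L$ as
$z\to0$, there is a largest $z_1\in(0,1)$ with $|w|=\delta_0$. On $[z_1,1]$,
inequality \eqref{eqP} and Gronwall's lemma give
$|P|^2\leq C\Pi z^{-C\delta_0}\leq C\Pi/z$, which is \eqref{point}.
For $z\leq z_1$, the bound $|w|\leq C$ gives $|y(z)|\leq C(z_1/z)^\alpha|y(z_1)|$.
Since $2\alpha<n-1$, \eqref{point} holds there as well.
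\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
(i) Apply Theorem~\ref{thm-pre} with $g(t)=t^\beta$ and $\theta_0$ close to $\pi/2$.

(ii) Set $\ell(t):=\frac1\alpha\log\|u(\cdot,t)\|_\infty$. If the assertion fails, then
there exists $\beta'\in(\beta_*,1)$ such that $\ell(t)\geq t^{\beta'}$ for large $t$.
We use the weight \eqref{Phi} with an exponent $\beta\in(\beta_*,\beta')$.

\emph{Choice of $\Lambda$.} The function $\underline\ell(t):=\min_{t'\geq t}\ell(t')$ is
finite and nondecreasing, and $\underline\ell(t)\geq t^{\beta'}$ for large $t$.
There are arbitrarily large $t_0$ such that
$$\underline\ell(t_0+2\tau)\leq2\ell_0,\qquad\hbox{where }\
\ell_0:=\underline\ell(t_0),\quad\tau:=\ell_0^{-1/2}.$$
Otherwise $\underline\ell$ would double infinitely often in a finite time.
Fix such a $t_0$, choose $t_2\geq t_0+2\tau$ with $\ell(t_2)\leq2\ell_0$, and set
$$t_1:=t_0+\tau,\qquad\Lambda:=\ell_0^2t_0.$$
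Then $t_2+\Lambda\leq\ell_0^C$ and
\begin{equation} \label{gap}
N(t_2)-N(t_1)\geq c\Lambda t_0^{\beta-1}\tau\geq c\,\ell_0^{3/2}.
\end{equation}

\emph{Smallness of $w$.} Let $t\geq t_1$. Lemma~\ref{lem-quant} with $\rho^2=t/2$ gives
\begin{equation} \label{small}
|w|+r|w_r|\leq\exp(-ct^{\beta'})\qquad\hbox{for }\
\exp(-ct^{\beta'})\leq r\leq ct^{(1+\beta')/2}.
\end{equation}
Put $l:=\underline\ell(t-\tau)\geq\max(\ell_0,ct^{\beta'})$. The same lemma with
$\rho^2=\tau$ gives $|w|\leq e^{-cl}$ for $e^{-cl}\leq r\leq1$.
Notice that $N+\kappa N\leq l^C$ and $N/z^2=t/r^2$. Hence, for each fixed $K$,
\begin{equation} \label{small2}
|w|+\frac{N|w|}{(1+z)^2}\to0\quad\hbox{as }t_0\to\infty,
\end{equation}
uniformly for $t\geq t_1$, $z\geq1/N$ and $r\leq K\sqrt t$.

\emph{The energy inequality.} By \eqref{univ}, $w\leq C_1$ for $r\leq\sqrt t$. Let
$\Gamma(0)=0$, let $\Gamma'(w)=(L+w)^p-L^p$ for $-L\leq w\leq C_1$, and continue
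$\Gamma'$ linearly for $w\geq C_1$. We apply Lemma~\ref{lem-id} to $v:=\chi_1(\eta)y$,
where the cut-off function $\chi_1$ equals one on $[0,\eta_1]$ and vanishes near
$\eta_1+1$ and beyond. We have
$$|2G-Vv^2|+|vG_v-2G|\leq C\min(|w|,1)\,v^2/r^2.$$
For $\eta\leq\eta_1$, \eqref{univ} gives $|F|\leq C|v|/t=C\kappa^2|v|/N$.
For $\eta\geq\eta_1$ we have $|F|\leq C$ and $e^{2\Phi}\leq Ce^{-2N}$.
So \eqref{id} and Lemma~\ref{lem-Phi} yield
$$E'\leq-\frac34\av{M^2}-\frac{\kappa^4}N\Bigl\langle\Bigl(\eps-\frac CN-\frac C{1+z}
-\frac{CN\min(|w|,1)}{(1+z)^2}\Bigr)v^2\Bigr\rangle+e_1,$$
where $e_1:=C(Nt)^{n/2}e^{-2N}$ satisfies $\int_1^\infty e_1\,dt\leq C$.

The last fraction is at most $C/K^2$ for $r\geq K\sqrt t$. Fix $K$ and $Z$ large.
By \eqref{small2}, for large $t_0$ and all $t\geq t_1$,
$$E'\leq-\frac34\av{M^2}-\frac{\kappa^4}N\Bigl(\frac\eps2\av{v^2}
-C\av{1_{\{z<Z\}}y^2}-CN\av{1_{\{z<1/N\}}y^2}\Bigr)+e_1.$$
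By Lemma~\ref{lem-Hardy}, the two terms with $y^2$ contribute at most
$$CZ\Bigl(\frac{\kappa^4}{NZ'}\av{v^2}+\frac{Z'}N\av{M^2}\Bigr).$$
We fix $Z'$ large and then take $t_0$ large. The assumptions of
Lemma~\ref{lem-Hardy} hold by \eqref{small2}, and we arrive at
\begin{equation} \label{mono}
E'\leq-\frac{\eps\kappa^4}{4N}\av{v^2}+e_1\qquad\hbox{for }t\geq t_1.
\end{equation}

\emph{Conclusion.} The function $v$ is supported in
$r\leq C\sqrt\Lambda\,t^{(1+\beta)/2}$, and $e^{2\Phi}\leq C\exp(C\Lambda t^\beta)$.
Since $\beta<\beta'$, estimate \eqref{small} shows that $E(t)\to0$ as $t\to\infty$.
Here the ball $r\leq\exp(-ct^{\beta'})$ is handled by \eqref{univ} and
$2\alpha+2<n$. Estimate \eqref{univ} also gives
$E(t_1)\leq\ell_0^C\exp(2\sigma N(t_1)/\beta)$. Since $\kappa^4/N\geq t^{-2}$,
integration of \eqref{mono} yields
$$\int_{t_1}^\infty t^{-2}\av{v^2}\,dt\leq\ell_0^C\exp(2\sigma N(t_1)/\beta).$$

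On the other hand, $\ell(t_2)\leq2\ell_0$. By comparison with spatially constant
solutions, $u\leq2e^{2\alpha\ell_0}$ for $t_2\leq t\leq t_2+ce^{-4\ell_0}$. For these $t$
and $r\leq ce^{-2\ell_0}$ we have $|v|=U_*-u\geq1$ and $z\leq1$, hence also
$\Phi\geq\sigma N(t_2)/\beta-C$. Therefore
$$\int_{t_1}^\infty t^{-2}\av{v^2}\,dt\geq\exp(2\sigma N(t_2)/\beta-C\ell_0).$$
The last two estimates give $N(t_2)-N(t_1)\leq C\ell_0$, which contradicts
\eqref{gap} for large $t_0$.
\end{proof}

\end{document}
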